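\documentclass{article}
\usepackage{latexsym,a4,amsmath,amssymb}
\makeatletter
\@addtoreset{equation}{subsection}
\makeatother
\renewcommand{\theequation}{\thesubsection.\arabic{equation}}
\newcommand{\separate}{\medskip\noindent}
\def\newsection{\separate\refstepcounter{subsection}{\large\bf\thesubsection\kern.3em}}
\def\state#1{\separate{\large\bf #1:\kern.3em}}
\def\Proof{\separate\underline{Proof:}\kern1em}
\def\QED{\hfill$\Box$}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\C{\rm P}_1}
\newcommand{\FD}{{\cal D}}
\newcommand{\FS}{{\cal S}}
\newcommand{\FY}{{\cal Y}}
\newcommand{\FK}{{\cal K}}
\newcommand{\SL}{{\bf SL}(2,\C)}
\newcommand{\SU}{{\bf SU}(2)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

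\begin{document}

\begin{center}
{\LARGE Continuous dressing deformations of compact\\[2mm]
constant mean curvature surfaces of higher genus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Tori of constant mean curvature (CMC) are described by a spectral curve
and a point of its Jacobian \cite{PS,Hi,Bo1}. Moving the point deforms
the torus and preserves its mean curvature, conformal type, Hopf
differential and area. These isospectral deformations are dressing
transformations, and they are the reason why CMC tori occur in continuous
families.

A compact CMC surface of genus $g\geq2$ has umbilics, and this mechanism
is not available. Dorfmeister and Haak \cite{DH} showed that one umbilic
makes the isotropy group under dressing trivial, and took this as evidence
that Krichever's method has no counterpart in higher genus. Heller
\cite{He1} showed that the monodromy is non-abelian. He also traced
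isospectral surfaces back to dressing at the values of the spectral
parameter where the monodromy is reducible \cite{He2}. Many compact
examples have been constructed \cite{La,Ka1,Ka2,HHT}, but along the known
families in $S^3$ the mean curvature is the parameter. This leaves a basic
question. Can a compact immersed CMC surface of genus $g\geq2$ in a space
form be deformed at all, if its mean curvature is kept fixed? We know of no
earlier example, isospectral or not.

The main result of this paper, Theorem~\ref{main}, gives examples in every
genus. For each $g\geq2$ and a dense set of mean curvatures, both $S^3$ and
$H^3$ contain a family of compact immersed CMC surfaces of genus $g$
parametrized by a two-sphere. The members of a family lie in one dressing
orbit and share their conformal type, Hopf differential and area. Each is
congruent to only finitely many others. Thus compact CMC surfaces of higher
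genus need not be isolated, and isospectral deformations survive the
presence of umbilics.

The deformations are simple factor dressings \cite{TU}. It is known that
all simple factors with a given pole preserve the topology of a surface if
its monodromy is $\pm I$ at that pole \cite{KSS,DK}. The difficulty is to
find a compact surface of higher genus which, besides closing up, has such
an additional point of trivial monodromy. For this we introduce a
construction of higher genus surfaces from hyperelliptic spectral data. We
match the monodromy of a Lam\'e equation on a long torus with a pair of
abelian integrals. The period conditions and the closing conditions then
turn into finitely many congruences, which can be solved simultaneously.

Several ingredients have predecessors. The passage from monodromy to
surfaces follows \cite{DPW,SKKR,He2}. Spectral data of tori were deformed
into data of higher genus surfaces, by a flow of cone angles, in \cite{HHS}.
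Lemma~\ref{lame} is an asymptotic formula of the kind found by Jimbo
\cite{Ji}. Section~\ref{seed} starts from the comb maps of Marchenko and
Ostrovskii \cite{MO}, and the Wronskian in Section~\ref{nondeg} comes from
the theory of isoperiodic deformations \cite{GS}.

Applications, including one to symmetric surfaces in $\R^3$, are given in
Section~\ref{appl}. We do not claim that the surfaces are embedded, and we
cannot prescribe their mean curvature exactly. In particular, the question
above is not settled here for minimal surfaces in $S^3$ or for compact
surfaces in $\R^3$.

\section{Dressing compact surfaces}

In this chapter we fix notation, reduce the problem to a statement about
monodromy, and state the main theorem.

\newsection\label{frames}
For $0<r<1$ let $\Lambda_r\SL$ be the group of smooth, untwisted loops on
the circle $C_r=\{|\lambda|=r\}$. The subgroup $\Lambda^+_r\SL$ consists of
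the loops which extend holomorphically to $|\lambda|<r$. The subgroup
$\Lambda_r\SU$ consists of those which extend holomorphically to
$r<|\lambda|<1/r$ and are unitary on $S^1$. Every loop has a unique Iwasawa
decomposition $FB$ with $F\in\Lambda_r\SU$, $B\in\Lambda_r^+\SL$ and $B(0)$
upper triangular with positive diagonal, and the factors depend smoothly on
the loop \cite{Mc}.

Let $\FD$ be the unit disk with coordinate $z$. An {\em extended frame} is
a smooth map $F:\FD\to\Lambda_r\SU$ with
\begin{equation}\label{mc}
F^{-1}dF=\begin{pmatrix}\frac12u_z&\lambda^{-1}e^u\\ Ee^{-u}&-\frac12u_z\end{pmatrix}dz
+\begin{pmatrix}-\frac12u_{\bar z}&-\bar Ee^{-u}\\ -\lambda e^u&\frac12u_{\bar z}\end{pmatrix}d\bar z,
\end{equation}
where $u$ is real and $E$ is holomorphic. By the Sym--Bobenko formulas
\cite{Bo2,SKKR} the maps
\begin{align}
\Psi&=F(e^{i\theta})F(e^{-i\theta})^{-1}\in S^3, & H&=\cot\theta, & &0<\theta<\pi,\label{symS}\\
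\Psi&=F(\lambda)F(\lambda)^*\in H^3, & H&=\frac{1+\lambda^2}{1-\lambda^2}, & &r<\lambda<1,\label{symH}
\end{align}
are conformal immersions of constant mean curvature $H$, for a suitable
choice of normal. Likewise $(\partial_\theta F)F^{-1}$, evaluated at
$\lambda=e^{i\theta}$, is a CMC immersion into $\R^3$. In each case the
metric and the Hopf differential are multiples of $e^{2u}|dz|^2$ and
$E\,dz^2$, with constant factors which do not depend on $F$.

Let $\Gamma$ be a Fuchsian group. We call $F$ {\em $\Gamma$-symmetric} if
$$F(\gamma z,\lambda)=\rho_\gamma(\lambda)F(z,\lambda)k_\gamma(z)$$
for a homomorphism $\rho:\Gamma\to\Lambda_r\SU$, the {\em monodromy}, and
diagonal unitary matrices $k_\gamma(z)$.

\state{Lemma}{\em Let $\Phi:\FD\to\Lambda_r\SL$ be smooth. Assume that
$\Phi^{-1}d\Phi$ extends holomorphically to $0<|\lambda|<r$ and that
$$\Phi^{-1}d\Phi=\lambda^{-1}\begin{pmatrix}0&v\\0&0\end{pmatrix}dz+\beta+O(\lambda),
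\qquad v>0,\quad \beta_{21}=v^{-1}E\,dz .$$
Then the unitary factor $F$ of $\Phi=FB$ is an extended frame with this $E$.
Assume further that $\Phi(\gamma z)=\rho_\gamma\Phi(z)j_\gamma(z)$, where
$\rho:\Gamma\to\Lambda_r\SU$ is a homomorphism and
$j_\gamma(z)\in\Lambda_r^+\SL$ is diagonal at $\lambda=0$. Then $F$ is
$\Gamma$-symmetric with monodromy $\rho$, and $k_\gamma$ is the unitary part
of $j_\gamma|_{\lambda=0}$.}

\Proof The form $F^{-1}dF=B(\Phi^{-1}d\Phi)B^{-1}-dB\,B^{-1}$ has a simple
pole at $\lambda=0$ and is skew-Hermitian on $S^1$. So it contains only the
powers $\lambda^{-1},1,\lambda$. If $b$ is the first diagonal entry of
$B(0)$, then the only non-zero entry of the residue is $b^2v\,dz$, and the
lower left entry of the constant term is $b^{-2}v^{-1}E\,dz$. Put
$e^u=b^2v$. Flatness determines the diagonal entries and gives \eqref{mc}.
The last assertion follows from the uniqueness of the decomposition.\QED

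\separate In particular, for $h_+\in\Lambda^+_r\SL$ the unitary factor
$h_+.F$ of $h_+F$ is again an extended frame. This is the dressing action.

\newsection\label{simple}
For $\lambda_0\in(r,1)$ and a line $L\in\CP$ with orthogonal projection
$\pi_L$ put
$$h_L=\pi_L+\frac{\lambda-\lambda_0}{1-\lambda_0\lambda}\,(I-\pi_L).$$
This matrix is unitary on $S^1$, and $h_L(1)=I$. After division by a square
root of its determinant it lies in $\Lambda_r^+\SL$. We write $F_L=h_L.F$.

\state{Proposition}{\em Let $\Sigma=\FD/\Gamma$ be a compact Riemann surface
with fundamental group $\Gamma$, and let $F$ be $\Gamma$-symmetric. Assume
that $\rho$ is irreducible on $C_r$ and that $\rho_\gamma(\lambda_0)=\pm I$
for all $\gamma\in\Gamma$. Then every $F_L$ is $\Gamma$-symmetric, with
monodromy $\rho^L=h_L\rho h_L^{-1}$ and with the same $E$. The metrics
$e^{2u_L}|dz|^2$ on $\Sigma$ all have the same area, and each is isometric to
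only finitely many others.}

\Proof Since $\rho(\lambda_0)$ is scalar, $\rho^L$ has no pole at
$\lambda_0$, and hence takes values in $\Lambda_r\SU$. The first assertion
now follows from Lemma~\ref{frames}, which also shows that $k_\gamma$ does
not depend on $L$.

The Gauss maps $F_L(1)\diag(i,-i)F_L(1)^{-1}$ form a smooth family of
harmonic maps into $S^2$, all equivariant for the same representation
$\rho(1)$. So their energy, a multiple of $\int(e^{2u_L}+|E|^2e^{-2u_L})$, is
constant. The integral of $e^{2u_L}-|E|^2e^{-2u_L}$ is fixed by the
Gauss--Bonnet theorem. Hence the area is constant.

Suppose $u_L=u_{L'}$. Then $F_{L'}=VF_L$ for some $V\in\Lambda_r\SU$, and
$h_{L'}^{-1}Vh_L$ commutes with $\rho$. It is therefore scalar, and taking
determinants we get $h_{L'}h_L^{-1}=\pm V$. The residue of the left side at
$\lambda_0$ is a non-zero multiple of $\pi_{L'}(I-\pi_L)$, so $L=L'$. Finally,
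an isometry between two of the metrics is one of the finitely many
holomorphic or antiholomorphic automorphisms of $\Sigma$.\QED

\newsection\label{main}
We can now state the main result.

\state{Theorem}{\em Let $g\geq2$ and let $M=S^3$ or $M=H^3$. There is a set
of numbers $H$, dense in $\R$ if $M=S^3$ and dense in $(1,\infty)$ if
$M=H^3$, with the following property. There are a compact Riemann surface
$\Sigma$ of genus $g$ and a smooth family of conformal immersions
$$\Psi_L:\Sigma\longrightarrow M,\qquad L\in\CP,$$
of constant mean curvature $H$ such that:
\begin{enumerate}
\item All $\Psi_L$ have the same area and the same Hopf differential. They
have four umbilics, each of order $g-1$.
\item The $\Psi_L$ lie in one dressing orbit, and their monodromies have the
same character for every $\lambda$.
\item Each $\Psi_L$ is isometric, and a fortiori congruent up to
reparametrization, to only finitely many $\Psi_{L'}$.
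\end{enumerate}}

\separate By Proposition~\ref{simple} we need a single frame whose monodromy
is $\pm I$ at the evaluation points of \eqref{symS} or \eqref{symH} and at one
more point $\lambda_0$. Its construction occupies the next three chapters.

\section{The Lam\'e equation}

From now on $k=g+1\geq3$ and $\sigma=4\sin^2(\pi/k)<4$.

\newsection\label{char}
Let $\Pi=\langle e_1,e_2,e_3\mid e_j^2,\ (e_1e_2e_3)^k\rangle$ be the
fundamental group of a sphere with cone points of orders $2,2,2,k$. We
consider projective representations of $\Pi$ given by trace-free matrices
$J_1,J_2,J_3\in\SL$ with $\tr J_1J_2J_3=2\cos(\pi/k)$. Put
$$A=J_1J_2,\quad B=J_2J_3,\qquad X=\tr A,\quad Y=\tr B,\quad Z=\tr AB.$$
The $J_j$ are unit vectors in $\mathfrak{sl}(2,\C)\cong\C^3$. Their scalar
products are $-X/2$, $-Y/2$, $Z/2$, and their Gram determinant is
$\cos^2(\pi/k)\neq0$. Expanding it gives
\begin{equation}\label{markov}
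X^2+Y^2+Z^2-XYZ=\sigma .
\end{equation}
Conversely, a solution of \eqref{markov} determines the triple up to
conjugation, and locally the triple can be chosen to depend holomorphically
on it. Changing the signs of two $J_j$ changes the signs of two of $X,Y,Z$. So
the projective representations are classified by the points
$(X^2,Y^2,Z^2)$ of
$$\FS=\{(s_1,s_2,s_3)\in\C^3;\ (s_1+s_2+s_3-\sigma)^2=s_1s_2s_3\}.$$
If $s_1,s_2,s_3\geq0$ and $s_1<4$, then the Gram matrix is real and positive
definite, and the representation is unitarizable.

The normal closure $\Pi'$ of $e_1e_2e_3$ has index four. It is the group of a
sphere with four cone points of order $k$. Let $\Pi_0'$ be the fundamental
group of the corresponding punctured sphere. It is freely generated by three
conjugates of $e_1e_2e_3$. Sending them to the corresponding conjugates of
$J_1J_2J_3$ gives a representation of $\Pi_0'$ in $\SL$ which is not affected
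by the sign changes. Its traces are polynomials in $X^2,Y^2,Z^2,XYZ$, and thus
polynomial functions on $\FS$.

At the point $o=(0,0,\sigma)\in\FS$ the vector $J_2$ is orthogonal to $J_1$ and
$J_3$. Then $J_1J_2J_3$ is a rotation of order $k$ about $J_2$, and each $J_j$
commutes with it or inverts it. So $\Pi'$ is mapped onto $\Z_k$, every cone
point going to a generator. Let $\Gamma$ be the kernel. It is the group of a
$k$-fold cyclic covering of the sphere, totally branched over four points, that
is, of a compact surface of genus $k-1=g$.

We shall use Fenchel--Nielsen coordinates on $\FS$. If
$A=\diag(\mu,\mu^{-1})$, then \eqref{markov} reads
\begin{equation}\label{b11}
(4-X^2)B_{11}B_{22}=\sigma-X^2.
\end{equation}
With $m=\mu^2$ and $n=-B_{11}/B_{22}$ we obtain
\begin{equation}\label{FN}
\begin{gathered}
X^2=m+m^{-1}+2,\qquad Y^2=\frac{\sigma-X^2}{4-X^2}\,(2-n-n^{-1}),\\
Z^2=\frac{\sigma-X^2}{4-X^2}\,\bigl(2-mn-(mn)^{-1}\bigr).
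\end{gathered}
\end{equation}
These formulas define a point of $\FS$ for all $m,n\in\C^*$ with $m\neq1$. They
are invariant under $(m,n)\mapsto(m^{-1},n^{-1})$, and $(m,n)=(-1,1)$ gives $o$.

\newsection\label{lame}
For $a\in\C$ and $\Re T>0$ consider the Lam\'e equation
\begin{equation}\label{lameeq}
\psi''=(V-\pi^2a)\psi,\qquad
V(w)=\Bigl(\frac1{k^2}-\frac14\Bigr)\sum_{j\in\Z}\frac{\pi^2}{\sin^2\pi(w+ijT)},
\end{equation}
on the torus $\C/(\Z+iT\Z)$. It is invariant under $w\mapsto-w$, and its
exponents at $w=0$ differ by $2/k$. So it defines a projective structure on the
quotient of the torus by $\pm1$, regarded as an orbifold with group $\Pi$. We
mark this orbifold so that $A$ and $B$ correspond to the periods $1$ and $iT$.
The holonomy is a point ${\cal L}(a,T)\in\FS$, holomorphic in $(a,T)$.

\state{Lemma}{\em Let $\FK\subset\C$ be a compact ring domain which is symmetric
about the real axis, separates $0$ from $\infty$, and on which
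$4\cos^2\pi\sqrt a$ omits the values $4$ and $\sigma$. There are a sign
$\varepsilon$ and functions $R_1,R_2$ of $(a,q)$, holomorphic near
$\FK\times\{0\}$, with $R_j(\bar a,\bar q)=\overline{R_j(a,q)}$ and $R_1(a,0)=0$,
such that the following holds. If $a\in\FK$ and $q=e^{-2\pi T}$ is small, then
${\cal L}(a,T)$ is given by \eqref{FN} with $m=e^{2\pi i\ell}$,
$n=\varepsilon e^{2\pi i\tau}$ and}
$$\ell=\sqrt a\,(1+R_1),\qquad \tau=i\sqrt a\,\bigl(T(1+R_1)+R_2\bigr).$$

\Proof Let $\alpha=\sqrt a$. It ranges over a connected ring which contains no
integer. Put $w_+=e^{2\pi iw}$ and $w_-=q/w_+$. In the strip $0<\Im w<\Re T$,
$$V=\pi^2\Bigl(1-\frac4{k^2}\Bigr)\sum_{j\geq0}
\Bigl(\frac{q^jw_+}{(1-q^jw_+)^2}+\frac{q^jw_-}{(1-q^jw_-)^2}\Bigr).$$
Let ${\cal B}_j$ be the Banach space of series
$\phi=\phi_0+\sum_{\nu>0}(\phi_\nu w_+^\nu+\phi_{-\nu}w_-^\nu)$ with norm
$\sum(1+|\nu|)^j2^{-|\nu|}|\phi_\nu|$. We multiply series by the rule $w_+w_-=q$.
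Then multiplication by $V$ is a compact operator ${\cal B}_2\to{\cal B}_0$ which
is holomorphic in $q$ near $0$.

The function $e^{i\pi\ell w}\phi$ solves \eqref{lameeq} if and only if
\begin{equation}\label{floquet}
\bigl((\partial_w+i\pi\ell)^2+\pi^2a-V\bigr)\phi=0 .
\end{equation}
For $q=0$ and $\ell=\alpha$ this operator is Fredholm of index zero and
triangular. Its diagonal entries $\pi^2(\alpha^2-(\alpha+2\nu)^2)$ vanish only
for $\nu=0$. So it is bijective on the series without constant term, and
\eqref{floquet} has a unique solution with $\phi_0=1$. The $\ell$-derivative of
the left side has constant term $-2\pi^2\alpha\neq0$. The implicit function
theorem gives a solution $(\ell,\phi)$ with $\phi_0=1$, holomorphic in
$(\alpha,q)$, with $\ell=\alpha+O(q)$. The solutions $\psi_\pm$ belonging to
$\pm\alpha$ diagonalize $A$. As $\det A=1$, the function $\ell$ is odd in
$\alpha$. This defines $R_1$.

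To compute $B$, let $y_0=(\log3)/2\pi$. Near $w=\frac12-iy_0$ we have
$$\psi_+(w+iT)=e^{-\pi T\ell}\,e^{i\pi\ell w}\,\phi(qe^{2\pi iw},e^{-2\pi iw}).$$
Apart from the first factor this is holomorphic in $(\alpha,q)$ up to $q=0$. The
same is true of the continuation along the segment to $\frac12+iy_0$, and of the
Cauchy data of the basis $\psi_\pm$ at that point. Therefore
$$B_{11}=e^{-\pi T\ell}G(\alpha,q),\qquad B_{22}=e^{\pi T\ell}G(-\alpha,q)$$
with $G$ holomorphic. By \eqref{b11}, $G$ has no zeros for small $q$. The symmetry
$w\mapsto-\bar w$ replaces $B$ by a conjugate under $A$, and gives
$G(\bar\alpha,\bar q)=\overline{G(\alpha,q)}$.

The function $-G(\alpha,q)/G(-\alpha,q)$ is inverted by $\alpha\mapsto-\alpha$.
So it has winding number zero and equals $\varepsilon e^{2\pi iG_1}$ with
$\varepsilon=\pm1$ and $G_1$ odd in $\alpha$. The sum
$G_1(\bar\alpha,\bar q)+\overline{G_1(\alpha,q)}$ is constant and odd, hence zero.
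Put $R_2=G_1/(i\alpha)$.\QED

\newsection\label{reconstruct}
The next result turns curves in $\FS$ into extended frames.

\state{Proposition}{\em Let $\chi$ be a holomorphic map from a neighbourhood of
$\{0<|\lambda|\leq1\}$ in $\C^*$ to $\FS$, and let $\cal Z$ be a finite subset of
$\{0<|\lambda|\leq 1\}$. Assume:
\begin{enumerate}
\item Near $0$ we have $\chi={\cal L}(a,T)$, where $a(\lambda)$ has a simple pole
and $T(\lambda)$ is holomorphic with $\Re T>0$.
\item On $S^1$ the coordinates of $\chi$ are non-negative, and $X^2<4$.
\item $\chi=o$ on $\cal Z$. Near each point of ${\cal Z}\setminus S^1$ the
coordinates $X^2$ and $Y^2$ are squares of holomorphic functions.
\end{enumerate}
Then for small $r$ there is a $\Gamma$-symmetric extended frame such that
$\FD/\Gamma$ is compact of genus $g$ and $E\,dz^2$ has four zeros of order $g-1$
on it. Its monodromy is irreducible on $C_r$, and $\rho_\gamma(\lambda)=\pm I$ for
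$\lambda\in\cal Z$, with a sign which depends only on $\gamma$.}

\Proof {\em The frame near $\lambda=0$.} The coverings $\Sigma_\lambda$ of the
orbifolds with modulus $T(\lambda)$ which belong to $\Gamma$ form a holomorphic
family. Realize their universal coverings as plane domains, with $\FD$ at
$\lambda=0$, on which $\Gamma$ acts by M\"obius transformations depending
holomorphically on $\lambda$ \cite{Be}. Near $\lambda=0$ the family has a smooth
trivialization whose horizontal disks are holomorphic
\cite[Proposition~9.5]{Vo}. This gives equivariant diffeomorphisms
$z\mapsto z_\lambda$ from $\FD$ onto these domains, holomorphic in $\lambda$, with
$z_0=z$.

In the coordinate $z_\lambda$ the projective structure \eqref{lameeq} is given by
$\psi''=\lambda^{-1}U\psi$ with $U$ holomorphic in $(z_\lambda,\lambda)$. Here
$E=U|_{\lambda=0}$ is such that $E\,dz^2$ is a non-zero multiple of $dw^2$. This
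differential has four zeros of order $k-2$ on $\Sigma_0$. Let $\Phi_0$ solve
$$\Phi_0^{-1}d\Phi_0=\begin{pmatrix}0&\lambda^{-1}\\U&0\end{pmatrix}dz_\lambda,
\qquad\Phi_0(0)=I .$$
Its rows have the form $(\lambda\psi',\psi)$, and $\psi$ transforms as a density of
weight $-\frac12$. After a choice of spin structure we therefore have
$\Phi_0(\gamma z)=\rho^0_\gamma\Phi_0(z)j_\gamma(z)$, with $j_\gamma$ holomorphic
in $\lambda$ and diagonal at $\lambda=0$. For small $\lambda\neq0$ the
representation $\rho^0$ is the holonomy of a projective structure on a compact
surface of genus at least two, so it is irreducible \cite{GKM}. Fix a small $r$.

\separate{\em A holomorphic representation.} Let $\cal M$ be the field of
meromorphic germs along the closed annulus $r\leq|\lambda|\leq1$. The map $\chi$
gives an absolutely irreducible character of $\Pi_0'$ with values in $\cal M$. The
associated quaternion algebra over $\cal M$ splits, because a generator has the
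two distinct eigenvalues $e^{\pm i\pi/k}\in\cal M$. So the character comes from a
representation $\rho$ over $\cal M$.

All traces are holomorphic. Hence at each of its finitely many poles $\rho$
preserves a lattice \cite[Chapters I.6.5 and II.1]{Se}. Near a point of
${\cal Z}\setminus S^1$, assumption 3 lifts $\chi$ to a holomorphic solution of
\eqref{markov}. By Section~\ref{char} the character is then realized by a
holomorphic family which is diagonal at that point, and there we take the lattice
given by this family. After conjugation with a meromorphic matrix, $\rho$ is thus
holomorphic on the annulus and diagonalizable at the points of
${\cal Z}\setminus S^1$.

\separate{\em Unitarization.} Write $K^\dagger(\lambda)=K(1/\bar\lambda)^*$. By
assumption 2 there is a non-zero meromorphic $K=K^\dagger$ near $S^1$ with
$\rho^\dagger K\rho=K$, and it is definite at all but finitely many points of
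$S^1$. Multiplying by $K_{11}$, and by $Q^\dagger Q$ for a scalar polynomial $Q$,
we make $K$ holomorphic and non-negative.

We claim that $K=W^\dagger W$ with $W$ holomorphic on the closed unit disk and
invertible in its interior (compare \cite{SKKR}). If $K$ is singular at
$\lambda_*\in S^1$, then in a suitable unitary basis its first row vanishes there,
and by positivity $K_{11}$ vanishes to second order. So the factor
$\diag(\lambda-\lambda_*,1)$ can be split off on both sides. After finitely many
steps $K$ is positive definite, and the claim is the Wiener--Hopf factorization.

Replace $\rho$ by $W\rho W^{-1}$. It is unitary on $S^1$, so it has no poles there,
and it takes values in $\Lambda_r\SU$. It is now diagonalizable at all points of
$\cal Z$, with the character of $o$.

\separate{\em The frame.} On the preimage of $\Gamma$ in $\Pi_0'$ the
representations $\rho$ and $\rho^0$ are projectively conjugate on $C_r$. Twisting
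$\rho$ by a sign character, which is independent of $\lambda$, we obtain a
representation of $\Gamma$ with $\rho=D\rho^0D^{-1}$ for a smooth loop $D$ on $C_r$.
It is $\pm I$ on $\cal Z$, with signs as asserted. Multiplying $D$ from the left by
$\diag(\lambda^j,1)$, and conjugating $\rho$ accordingly, we make the winding
number of $\det D$ zero. Then we scale $D$ to determinant one and apply
Lemma~\ref{frames} to $\Phi=D\Phi_0$.\QED

\section{Spectral data}

We now construct the abelian integrals which will play the parts of $\ell$ and
$\tau$ away from $\lambda=0$. Throughout, $x=\lambda+\lambda^{-1}$.

\newsection\label{seed}
Consider the polynomials
$$P(\xi)=c\,(2-\xi)(\xi-\xi_0)^2(\xi-\xi_1)^2,\qquad
\xi_0>2,\quad \xi_1>-2,\quad\xi_1\neq2,\xi_0,$$
with $c>0$ so small that $P<\sigma$ on $[-2,2]$. We write $t=(c,\xi_0,\xi_1,y)$,
where $y>0$ is a further parameter.

\state{Lemma}{\em For large $y$ there is a real entire function $\Delta=\Delta_t(x)$,
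depending smoothly on $t$, with the following properties.
\begin{enumerate}
\item $0\leq\Delta<\sigma$ on $[-2,2]$, $\Delta(-2)>0$ and $\Delta'(-2)\neq0$.
\item There is $b_+>2$ such that near the arc $(b_+,\infty]$ of the Riemann sphere
$\Delta=4\cos^2\pi\sqrt a$. Here $a$ is real, meromorphic and locally univalent, and
$\sqrt a$ increases from $5/2$ to $\infty$ along the arc.
\item Off this arc, $\Delta$ has exactly the simple zeros $2,b_+$ and two real double
zeros $x_0,x_1$. The function $\Delta-4$ has exactly five zeros there, all simple:
one is $b_-<-2$, the others are not real. All these points lie in $\Re x\leq b_+$,
and $x_j\to\xi_j$ as $y\to\infty$.
\item $\Delta$ has three simple critical points, different from $\pm2$, with values
other than $0$ and $4$. If these three values and $\Delta(-2)$ are constant along a
smooth curve of parameters, then $t$ is constant.
\end{enumerate}}

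\Proof Let $\ell$ map the upper half plane conformally onto the first quadrant minus
the slit $[\frac52,\frac52+iy]$, with $\infty\mapsto\infty$. The function
$\Delta^0=4\cos^2\pi\ell$ is real on the real axis, so it extends to an entire
function. Likewise $\ell^2$ extends across $\infty$ with a simple pole. Let
${\cal E}_y=\{4\cos^2\pi\ell;\ |\Im\ell|<y\}$, the interior of an ellipse. The
preimage of the rectangle $(0,\frac52)\times(0,y)$ and its mirror image form,
together with their common real interval, a Jordan domain $O$. The map
$\Delta^0:O\to{\cal E}_y$ is proper of degree five.

Choose $y'<y$ such that ${\cal E}_{y'}$ contains the critical values of $P$. Over the
ring ${\cal E}_y\setminus\overline{{\cal E}_{y'}}$, both $\Delta^0|_O$ and $P$ are
connected unbranched coverings of degree five. Exactly one isomorphism between them
commutes with complex conjugation. Remove from the Riemann sphere the part of $O$ over
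$\overline{{\cal E}_{y'}}$, and use this isomorphism to glue in $P^{-1}({\cal E}_y)$.
The result is a sphere with a real structure, depending smoothly on $t$. Let $x$ be
its real coordinate with $x=\infty$ at $\infty$ and $x=\pm2$ at $\xi=\pm2$. The
functions $\Delta^0$ and $P$ combine to an entire function $\Delta(x)$.

Let $b_+$ be the right hand foot of the slit. Properties 1 and 2 and the list in 3
are read off from $P$ and $\ell$. As $y\to\infty$, the function $x(\xi)$ is univalent
on domains which exhaust $\C$, and it fixes $\pm2$. So it converges to the identity,
and $b_+\to+\infty$. This completes 3.

The three critical values are $-4\sinh^2\pi y$, at the tip of the slit, and the two
non-zero critical values of $P$. If they are constant along a curve, then $y$ is
constant and the derivative $\dot P$ vanishes at all four critical points of $P$. So
$\dot P/P'$ is a polynomial of degree at most one. It vanishes at $2$, and also at $-2$
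if $\Delta(-2)$ is constant. Hence $\dot P=0$.\QED

\newsection\label{curve}
From now on we regard $\Delta$ and $a$ as functions of $\lambda$ on the closed unit
disk. Let $\beta_+\in(0,1)$ and $\beta_-\in(-1,0)$ be the points over $b_\pm$, and let
$\beta_1,\beta_2,\bar\beta_1,\bar\beta_2$ be the non-real zeros of $\Delta-4$. Let
$\lambda_0,\lambda_1$ lie over $x_0,x_1$. Then $\lambda_0\in(\beta_+,1)$. If $\xi_1<2$,
then $\lambda_1\in S^1$ and we take $\Im\lambda_1>0$. Otherwise
$\lambda_1\in(\beta_+,1)$. The zero $x=2$ becomes a double zero at $\lambda=1$.

Let $\FY$ be the double covering of the closed disk branched over $0$ and over the six
points $\beta_\pm,\beta_j,\bar\beta_j$. The words ``odd'' and ``even'' refer to the
interchange of sheets. The equation $m+m^{-1}+2=\Delta$ defines a holomorphic function
$m=e^{2\pi i\ell}$ on $\FY\setminus\{0\}$, with $\ell=\sqrt a$ near $0$. The multivalued
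function $\ell$ is real over $S^1$. Let $\iota$ be the lift of
$\lambda\mapsto\bar\lambda$ with $\sqrt a\circ\iota=\overline{\sqrt a}$. It fixes the
points over $(0,\beta_+)$ and interchanges the sheets over $(\beta_+,1)$.

By the Dirichlet problem there is a unique multivalued holomorphic function $p=p_t$ on
$\FY\setminus\{0\}$ such that $\Im p$ is single-valued and vanishes over $S^1$, and
$p-i\sqrt a\to0$ at $0$. By uniqueness $\Im p$ is odd and $\iota$-invariant, and near $0$
the function $p$ is odd and satisfies $p\circ\iota=-\bar p$. In particular $\Im p$
vanishes at the six branch points and over $(\beta_+,1)$. The definition applies to any
nearby symmetric position of the branch points and any nearby real residue of $a$, and
$p$ depends smoothly on these data.

\state{Lemma}{\em The function $p/(i\sqrt a)$ is positive on $[0,\beta_+)$.}

\Proof The function is real there and equals $1$ at $0$. So it suffices to show that
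$\Im p\neq0$ for $\Re x>b_+$.

Consider $v=|\Im p|$ as a continuous function on the $x$-plane, vanishing on $[-2,2]$. It
is harmonic where it is positive. So it is subharmonic, with Riesz measure $\mu$ carried
by $\{v=0\}$. Near $\infty$ this set is the negative real axis, and it carries positive
mass. Since $v=O(|x|^{1/2})$, Hadamard's representation \cite[Chapter~4]{HK} gives
$$v(x)-v(x')=\int\log\Bigl|\frac{x-\xi}{x'-\xi}\Bigr|\,d\mu(\xi).$$
Let $x_*$ be a zero of $v$ with maximal real part. For $x=x_*+\delta$ and
$x'=x_*-\delta$ with small $\delta>0$, the integrand is non-negative and the integral is
at least a positive multiple of $\delta$. If $\Re x_*>b_+$, then $x_*$ is not a branch
point, and near $x_*$ the function $v$ is the absolute value of a harmonic function
vanishing at $x_*$. The left side is then $O(\delta^2)$, a contradiction.\QED

\newsection\label{nondeg}
Choose disjoint paths from $0$ to the six branch points, symmetrically under conjugation,
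using the real axis for $\beta_\pm$. Choose also paths to $\lambda_0$ and $\lambda_1$ which
avoid the branch points. Continuing $p$ along lifts of these paths we define
$$\Theta(p)=\bigl(p(\beta_-),\,p(\beta_1),\,p(\beta_2),\,p(\lambda_0),\,p(\lambda_1)\bigr)\in\R^5 .$$
The remaining branch values are determined by symmetry. Namely
$p(\bar\beta_j)=-p(\beta_j)$, and $p(\beta_+)=0$ because this value is both real and
imaginary. Continuation around $0$ changes $p$ into $-p$, and continuation around a branch
point $\beta$ changes it into $2p(\beta)-p$.

\state{Lemma}{\em For a dense set of $t$, the map $(s,t)\mapsto s\,\Theta(p_t)$ has
invertible differential at $(1,t)$.}

\Proof The rank does not depend on $s>0$. If the lemma fails, then by the constant rank
theorem there is a regular curve $(s,t)$ along which $s\,\Theta(p_t)$ is constant. Put
$\hat p=sp_t$, and let a dot denote the derivative along this curve at fixed $\lambda$. The
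branch values of $\ell$ and $\hat p$ are constant, so $\dot\ell$ and $\dot{\hat p}$ are
single-valued and odd. Hence
$$\omega=\dot{\hat p}\,d\ell-\dot\ell\,d\hat p$$
is a differential on the $\lambda$-disk. Where $\ell$ is a local coordinate on $\FY$, we have
$\omega=\delta\hat p\,d\ell$, with $\delta\hat p$ the derivative of $\hat p$ at fixed $\ell$.
This applies at the six branch points, so $\omega$ is holomorphic there. It has at most a
double pole at $0$ and is real along $S^1$. Together with the symmetry $\iota$ this gives
$$\omega=i\,(c_1x+c_2)\,\frac{d\lambda}\lambda,\qquad c_1,c_2\in\R .$$
At $\lambda_0$ and $\lambda_1$ we have $d\ell\neq0$, and the values of $\ell$ and $\hat p$ are
constant along the curve. So $\omega$ vanishes at $x_0$ and at $x_1\neq x_0$. Thus $\omega=0$
and $\delta\hat p=0$.

If $t$ were constant, we would have $\omega=\dot s\,p\,d\ell\neq0$. So on some interval one of
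the four values in Lemma~\ref{seed}.4 has non-zero derivative. It belongs to a simple zero of
$d\ell$, which for the value $\Delta(-2)$ lies over $\lambda=-1$. Near this zero write
$\ell=\ell_0+\upsilon^2$ and $\hat p=\sum p_j\upsilon^j$, where $\dot\ell_0\neq0$. The equation
$\delta\hat p=0$ reads $2\dot p_{j-2}=j\,\dot\ell_0\,p_j$ for $j\geq1$, with $p_{-1}=0$. By
induction all odd coefficients vanish. So the local involution $\upsilon\mapsto-\upsilon$
preserves both $d\ell$ and $dp$.

We show that this is impossible. By reflection in $S^1$, the differentials $d\ell$ and $dp$ extend
meromorphically to the compact double $\hat\FY$ of $\FY$, with poles only at $0$ and $\infty$. The
function $R=dp/d\ell$ has $R(0)=i$ and $R(\infty)=-i$, so it is not constant. The graph of the
involution lies in an irreducible component of the curve $\{R(Q)=R(Q')\}\subset\hat\FY\times\hat\FY$.
Let $\pi_1,\pi_2$ be the two projections of its normalization. Then $\pi_1^*d\ell=\pi_2^*d\ell$. At a
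point where $\pi_1=0$, the value of $\pi_2$ is a pole of $d\ell$ with $R=i$, so $\pi_2=0$ as well.
Near this point $\ell\circ\pi_2-\ell\circ\pi_1$ is a constant. This constant is a period of $R$,
regarded as a non-constant holomorphic function of $\ell$ near $\ell=\infty$. So it is zero. Then
$\pi_1=\pi_2$, which contradicts the choice of the component.\QED

\section{The construction}

\newsection\label{setup}
Fix a parameter $t^0$ as in Lemma~\ref{nondeg}. Choose $\lambda_*\in(0,\beta_+)$ with
$\frac52<\sqrt{a(\lambda_*)}<\frac52+\frac1k$. Choose thin Jordan neighbourhoods
$\Omega_1\Subset\Omega_2$ of the segment $[0,\lambda_*]$, with analytic boundaries and symmetric about
the real axis. Put
$$\A=\Omega_2\setminus\overline{\Omega_1},\qquad W=\{|\lambda|\leq1\}\setminus\overline{\Omega_1}.$$
By Lemmas~\ref{seed} and \ref{curve} we can arrange the following for all $t$ near $t^0$.
\begin{itemize}
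\item On a neighbourhood of $\overline{\Omega_2}$ the function $a_t$ is univalent, the only branch point
is $0$, and $\Re\,(p_t/(i\sqrt{a_t}))\geq c_0>0$.
\item On $\overline\A$ the function $\Delta_t$ omits $0$, $4$ and $\sigma$. The set $a_t(\overline\A)$ lies
in the interior of a fixed ring $\FK$ as in Lemma~\ref{lame}.
\item The only zeros of $\Delta_t-4$ in $W$ are $\beta_-,\beta_j,\bar\beta_j$.
\end{itemize}
For the second point note that $\Delta\in[0,4]$ only if $\sqrt a$ is real. On $\A$ this happens only just to
the right of $\lambda_*$, where $0<\Delta<\sigma$. Let $\varepsilon,R_1,R_2$ be given by Lemma~\ref{lame}, and
put $c_1=1+\max_\FK|R_2(\cdot,0)|$.

Let $N$ be large. Choose $\Theta_N\in\R^5$ at distance at most $3$ from $N\Theta(p_{t^0})$ such that every
component $\vartheta$ of $\Theta_N$ satisfies
\begin{equation}\label{quant}
\varepsilon e^{2\pi i\vartheta}=1 .
\end{equation}
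Let ${\cal X}_N$ be the set of quadruples $(s,t,\eta,\varphi)$ of the following kind. The point $(s,t)$ lies in
a fixed small closed ball about $(1,t^0)$. The functions $\eta,\varphi$ are holomorphic on $\A$ and real on the
real axis, with $|\eta|\leq1/N$ and $|\varphi|\leq c_1$. In the topology of locally uniform convergence,
${\cal X}_N$ is compact and convex. We define a map of ${\cal X}_N$ into itself in three steps. All
$O$-terms are uniform on ${\cal X}_N$ and in $N$.

\separate{\em Step 1.} By Cauchy's formula $\eta=\eta_+-\eta_-$, where $\eta_-$ is holomorphic on $\Omega_2$, and
$\eta_+$ is holomorphic outside $\overline{\Omega_1}$ and vanishes at $\infty$. Both are $O(1/N)$ on their whole
domains: near either boundary curve of $\A$, one of them is estimated by its Cauchy integral and the other by the
equation. Put
$$\zeta(\lambda)=\eta_+(\lambda)-\eta_+(1/\lambda),\qquad \zeta_0(\lambda)=\eta_-(\lambda)-\eta_+(1/\lambda).$$
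Then $\zeta-\zeta_0=\eta$ on $\A$, and $\zeta$ is imaginary on $S^1$. Define
$$\tilde\Delta(\lambda)=\Delta_t(\lambda e^{\zeta})\ \mbox{ on }W,\qquad
\tilde a(\lambda)=a_t(\lambda e^{\zeta_0})\ \mbox{ on }\Omega_2 .$$
We still have $0\leq\tilde\Delta<\sigma$ on $S^1$, and $\tilde a$ has a simple pole at $0$. The zeros of
$\tilde\Delta$ and $\tilde\Delta-4$ in $W$ are those of $\Delta_t$ and $\Delta_t-4$, with the same multiplicities and
symmetries, displaced by $O(1/N)$. We keep their names. Let $\tilde\FY$ be the covering branched over $0$ and the
six displaced points. Let $\tilde m(\lambda)=m_t(\lambda e^\zeta)$ over $W$, and let $\tilde p$ be the integral of
Section~\ref{curve} for $\tilde\FY$ and $\tilde a$.

\separate{\em Step 2.} We construct a holomorphic function $T$ on $\Omega_2$, real on the real axis, such that
\begin{equation}\label{tau}
\tau=i\sqrt{\tilde a}\,(T+\varphi)
\end{equation}
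continues from $\A$ to a multivalued function over $W$ whose imaginary part is single-valued, odd, and zero over
$S^1$.

Let $J=\Im(i\sqrt{\tilde a}\,\varphi)$. Let $\kappa$ be a fixed symmetric cut-off function which is $0$ near
$\overline{\Omega_1}$ and $1$ near the complement of $\Omega_2$. The form $\partial\bar\partial(\kappa J)$ has compact
support over $\A$. Solve $\partial\bar\partial v=\partial\bar\partial(\kappa J)$ on $\tilde\FY$, with $v=0$ over $S^1$.
The solution is odd and $\iota$-invariant. Over $\Omega_2$ the function $v-\kappa J$ is the imaginary part of an odd
holomorphic function $\tau_0$. Over $W$ the function $v+(1-\kappa)J$ is harmonic. It is the imaginary part of the
continuation $\tau_1$ of $\tau_0+i\sqrt{\tilde a}\,\varphi$. Put
$$T=\frac{Ns\,\tilde p+\tau_0}{i\sqrt{\tilde a}},\qquad\mbox{so that}\qquad\tau=Ns\,\tilde p+\tau_1 .$$

By elliptic estimates, $\tau_0$ is $O(1)$ away from $\partial\Omega_2$, and $\tau_1$ is $O(1)$ along fixed paths away
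from $\partial\Omega_1$. Since $\tau_1-\tau_0=i\sqrt{\tilde a}\,\varphi$, the bound for $\tau_0$ holds on all of
$\Omega_2$. The data which determine $\tilde p$ differ from those of $p_t$ by $O(1/N)$. Define $\Theta(\tau)\in\R^5$ as
in Section~\ref{nondeg}, starting the paths in $\A$. Then
\begin{equation}\label{est}
T=Ns\,\frac{p_t}{i\sqrt{a_t}}+O(1)\ \mbox{ on }\Omega_2,\qquad \Theta(\tau)=Ns\,\Theta(p_t)+O(1).
\end{equation}
In particular $T=O(N)$, $\Re T\geq c_0N/2$, and $q=e^{-2\pi T}$ is exponentially small in $N$.

\separate{\em Step 3.} With $R_j=R_j(\tilde a,q)$ on $\A$, define $(s',t',\eta',\varphi')$ by
\begin{align*}
\eta'&=\log\frac{a_t^{-1}\bigl(\tilde a\,(1+R_1)^2\bigr)}{\lambda e^{\zeta_0}},\qquad\qquad \varphi'=TR_1+R_2,\\
Ns'\,\Theta(p_{t'})&=\Theta_N-\bigl(\Theta(\tau)-Ns\,\Theta(p_t)\bigr).
\end{align*}
Since $R_1=O(q)$, we have $|\eta'|\leq1/N$ and $|\varphi'|\leq c_1$ for large $N$. Both functions are real on the real
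axis. By \eqref{est} and Lemma~\ref{nondeg}, the last equation has a unique solution near $(1,t^0)$, and this solution
is $(1,t^0)+O(1/N)$.

\separate So we have a map ${\cal X}_N\to{\cal X}_N$. It is continuous: $\eta_\pm$ are Cauchy integrals over curves
inside $\A$, the function $v$ depends only on the branch points and on the values of $J$ on a compact set, and the
remaining operations are pointwise. By the Schauder--Tychonoff theorem it has a fixed point. At a fixed point
$\Theta(\tau)=\Theta_N$, and over $\A$
\begin{equation}\label{match}
\tilde m=e^{2\pi i\sqrt{\tilde a}\,(1+R_1)},\qquad \tau=i\sqrt{\tilde a}\,\bigl(T(1+R_1)+R_2\bigr).
\end{equation}

\newsection\label{finish}
We can now give the

\separate\underline{Proof of Theorem~\ref{main}:}\kern1em
Take a fixed point as above and put $n=\varepsilon e^{2\pi i\tau}$. As for $p$, symmetry gives $\tau(\beta_+)=0$ and
$\tau(\bar\beta_j)=-\tau(\beta_j)$. By \eqref{quant}, $2\tau(\beta)\in\Z$ at all six branch points. The continuations of
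$\tau$ over $W$ are generated by $\tau\mapsto-\tau$ and $\tau\mapsto2\tau(\beta)-\tau$. Hence $n$ is single-valued on the
part of $\tilde\FY$ over $W$, and the interchange of sheets inverts both $\tilde m$ and $n$. Moreover, by \eqref{quant},
\begin{equation}\label{none}
n=1\quad\mbox{over}\quad\beta_-,\ \beta_1,\ \bar\beta_1,\ \beta_2,\ \bar\beta_2,\ \lambda_0,\ \lambda_1,\ \bar\lambda_1 .
\end{equation}

Inserting $(\tilde m,n)$ in \eqref{FN} gives a meromorphic map $\chi$ from $W$ to $\FS$ with $X^2=\tilde\Delta$. Poles can
occur only at the five simple zeros of $\tilde\Delta-4$. There $\tilde m=n=1$, so the numerators in \eqref{FN} vanish and
$\chi$ is holomorphic. Over $S^1$ we have $|\tilde m|=|n|=1$ and $0\leq\tilde\Delta<\sigma$. So $\chi$ extends across $S^1$,
and its coordinates are non-negative there. By \eqref{match} and Lemma~\ref{lame}, $\chi={\cal L}(\tilde a,T)$ on $\A$. This
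formula extends $\chi$ holomorphically to $\Omega_2\setminus\{0\}$.

Let ${\cal Z}=\{\lambda_0,\lambda_1,\bar\lambda_1\}$. At these points $\tilde\Delta$ has double zeros and
$(\tilde m,n)=(-1,1)$. So $\chi=o$ there, and $X^2$ is locally a square. The same holds for $Y^2$, because
$2-n-n^{-1}=-(n-1)^2/n$. All assumptions of Proposition~\ref{reconstruct} are satisfied. We obtain a $\Gamma$-symmetric
frame $F$ whose monodromy is irreducible on $C_r$ and equals $\pm I$ on $\cal Z$, with the same sign at all points of
$\cal Z$.

Now apply Proposition~\ref{simple} at $\lambda_0$. The monodromy of $F_L$ at $\lambda_1$ and $\bar\lambda_1$ is still
$\pm I$, with the same signs. If $\xi_1<2$, then $\lambda_1=e^{i\theta}$, and \eqref{symS} defines immersions $\Psi_L$ of
$\Sigma=\FD/\Gamma$ into $S^3$. If $\xi_1>2$, then \eqref{symH}, evaluated at $\lambda_1$, defines immersions of $\Sigma$ into
$H^3$. Assertions 1--3 follow from Propositions~\ref{simple} and \ref{reconstruct}.

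In both cases $H=x/\sqrt{|4-x^2|}$ with $x=\lambda_1+\lambda_1^{-1}$. The number $\xi_1$ is arbitrary in $(-2,2)$ or in
$(2,\infty)$. By taking $y$ large, then a nearby $t^0$ as in Lemma~\ref{nondeg}, and then $N$ large, we bring $x$ as close to
$\xi_1$ as we wish. So the values of $H$ are dense.\QED

\section{Applications}\label{appl}

\newsection
Theorem~\ref{main} rules out a general finiteness theorem in higher genus, even if the conformal type is fixed.

\state{Corollary}{\em In every genus $g\geq2$ there are uncountably many pairwise non-congruent compact immersed CMC surfaces
in $S^3$, and likewise in $H^3$, with the same mean curvature, area, conformal type and Hopf differential.}

\newsection
The same frames give deformations of symmetric surfaces in $\R^3$, the setting of \cite{DH}.

\state{Corollary}{\em For every $g\geq2$ there are a Fuchsian surface group $\Gamma$ of genus $g$, a homomorphism
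$\nu:\Gamma\to\R^3$, and a smooth family of complete conformal immersions $\Psi_L:\FD\to\R^3$, $L\in\CP$, of mean curvature
one with
$$\Psi_L\circ\gamma=\Psi_L+\nu(\gamma),\qquad\gamma\in\Gamma .$$
They have the same Hopf differential and pairwise different metrics.}

\Proof Take $\xi_1<2$ and evaluate $(\partial_\theta F_L)F_L^{-1}$ at $\lambda_1$. As $\rho_\gamma(\lambda_1)=\pm I$, the
element $\gamma$ acts by translation through $h_L(\partial_\theta\rho_\gamma)\rho_\gamma^{-1}h_L^{-1}$, taken at $\lambda_1$.
Rotate by $h_L(\lambda_1)^{-1}$ and rescale.\QED

\newsection
The undressed frame $F$ closes up at $\lambda_0$ as well as at $\lambda_1,\bar\lambda_1$. Using \eqref{symH} at the first point
and \eqref{symS} at the others, we obtain compact surfaces on both sides of Lawson's correspondence \cite{La}.

\state{Corollary}{\em In every genus $g\geq2$ there is a compact surface with CMC immersions into both $S^3$ and $H^3$ whose
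metrics, and whose Hopf differentials, agree up to constant factors.}

\state{Remark}Our results are consistent with \cite{DH}. The isospectral families of tori come from a large abelian group tied
to the isotropy of the dressing action, and with umbilics that isotropy is trivial. The families found here come instead from a
single value of $\lambda$ at which the centralizer of the monodromy jumps from $\{\pm I\}$ to $\SL$. Accordingly they are
parametrized by $\CP$ and not by a torus.

\end{document}
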